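\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,float,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert #1\rVert_\infty}

\title{Tight Bounds for Approximating Measures\\ by Point Sets in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every probability measure in the plane can be approximated by $N$ points with star discrepancy at most $\frac12\log_2N+4$. The best previous bound was $O(\log^{3/2}N)$. By Schmidt's theorem, no planar measure is therefore harder than the uniform one, up to a constant factor. This settles the planar case of a question of Aistleitner, Bilyk and Nikolov. A refinement also attains the optimal $L_p$-discrepancy $O(\sqrt{p\log N})$ for every measure. The construction fixes the heights of the points and chooses their horizontal coordinates digit by digit, with a constant loss per digit. It is special to two directions: for homothets of a convex polygon, the discrepancy of the worst measure is $\Theta(\log N)$ if the polygon is a parallelogram, and $\Theta(\log^{3/2}N)$ otherwise.
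\end{abstract}

\section{Introduction}\label{sec:intro}

Given a Borel probability measure $\mu$ on $\R^2$, we would like to place $N$ points so that every axis-parallel rectangle receives about its fair share of them. For a multiset $P$ of $N$ points, the \emph{error} of a set $S$ is $|P\cap S|-N\mu(S)$. Let $D_P(x,y)$ be the error of the quadrant $(-\infty,x]\times(-\infty,y]$. The \emph{star discrepancy} of $P$ is $\norm{D_P}=\sup_{x,y}|D_P(x,y)|$, and every axis-parallel rectangle has error at most $4\norm{D_P}$ in absolute value. For the uniform measure on the unit square, the least possible star discrepancy has order $\log N$~\cite{vdC35,Sch72}. Aistleitner, Bilyk and Nikolov~\cite{ABN18} asked, in each dimension, whether some measure is harder to approximate than the uniform one.

\paragraph{Main result.}
In the plane, the answer is no. Below, point sets may contain repeated points, and $|S|$ denotes Lebesgue measure when $S\subseteq\R$.

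\begin{theorem}\label{thm:main}
For every Borel probability measure $\mu$ on $\R^2$ and every integer $N\ge1$, there is an $N$-point set $P$ with
\[
\norm{D_P}\le\tfrac12\log_2N+4 .
\]
\end{theorem}

If $\mu$ is supported on the unit square, then our points lie in the unit square. With a slightly larger constant, we can also make the error much smaller at most corners $(x,y)$.

\begin{theorem}\label{thm:tail}
There is a constant $c>0$ with the following property. For every Borel probability measure $\mu$ on $[0,1]^2$ and every $N\ge2$, there is an $N$-point set $P\subseteq[0,1]^2$ with $\norm{D_P}\le\log_2N+6$ and
\[
\bigl|\{x\in[0,1]:|D_P(x,y)|\ge t\}\bigr|\le6e^{-ct^2/\log N}\qquad\text{for all }y\text{ and all }t>0 .
\]
\end{theorem}

Integrating over $t$ and $y$ gives $\lVert D_P\rVert_{L_p([0,1]^2)}=O(\sqrt{p\log N})$ for all $1\le p<\infty$. The dependence on $N$ is optimal, because the uniform measure forces $\Omega(\sqrt{\log N})$ already for $p=1$~\cite{Hal81}.

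The answer changes when the test sets have sides in a third direction. A \emph{homothet} of a convex polygon $B$ is a set $tB+v$ with $t>0$ and $v\in\R^2$. Polygons are closed and have nonempty interior.

\begin{theorem}\label{thm:three}
There is a constant $c>0$ with the following property. Let $B$ be a convex polygon that is not a parallelogram, and let $N\ge3^5$. Then there is a probability measure $\mu$ such that, for every $N$-point set, some homothet of $B$ has error at least $c\log^{3/2}N$ in absolute value.
\end{theorem}

For the uniform measure on the unit square, polygons with sides in any fixed finite set of directions admit error $O(\log N)$~\cite{CT07}. So the measures of Theorem~\ref{thm:three} are harder than the uniform one. Write
\[
\Delta_B(N)=\sup_\mu\ \inf_{|P|=N}\ \sup_{S}\ \bigl||P\cap S|-N\mu(S)\bigr|,
\]
where $S$ ranges over the homothets of $B$. Combining our theorems with the bounds of Schmidt~\cite{Sch72} and Nikolov~\cite{Nik17} determines this quantity for every polygon.

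\begin{corollary}[The worst measure in the plane]\label{cor:main}
Fix a convex polygon $B$. If $B$ is a parallelogram, then $\Delta_B(N)=\Theta(\log N)$. Otherwise $\Delta_B(N)=\Theta(\log^{3/2}N)$.
\end{corollary}

\paragraph{Previous bounds.}
The earlier upper bounds for general measures (Table~\ref{tab:bounds}) were derived from combinatorial discrepancy. The best of them, $O(\log^{3/2}N)$, halves a large sample from $\mu$ repeatedly, using Nikolov's colorings~\cite{Nik17,ABN18}. Wei~\cite{Wei26} recently proved that these colorings are optimal, so this route cannot give more. Maga~\cite{Mag26} records the planar question as open. For the $L_p$-discrepancy of the worst planar measure, Ullrich~\cite{Ull26} lists the bounds $\Omega(\log^{1/2}N)$ and $O(\log^{3/2}N)$. He also shows that measures harder than the uniform one exist in every dimension $d\ge3$. Theorems~\ref{thm:main} and~\ref{thm:tail} close both planar gaps at the lower end.

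\begin{table}[H]
\centering
\begin{tabular}{@{}lll@{}}
\toprule
bound & reference & remark\\
\midrule
$O(\log^4N)$ & Beck~\cite{Bec84} & \\
$O(\log^{7/2}N)$ & Aistleitner and Dick~\cite{AD14} & \\
$O(\log^{3/2}N)$ & Aistleitner, Bilyk and Nikolov~\cite{ABN18} & from \cite{Nik17}\\
$O(\log N)$ & \textbf{this paper} & deterministic construction\\
\midrule
$\Omega(\log N)$ & Schmidt~\cite{Sch72} & uniform measure\\
\bottomrule
\end{tabular}
\caption{Bounds for the star discrepancy of the worst measure in the plane.}
\label{tab:bounds}
\end{table}

\paragraph{The proof in four steps.}
Our starting point is the scheme of Wei~\cite{Wei26}. He keeps the heights of the points fixed, exposes the horizontal coordinates digit by digit, and measures the error on cells that become narrower and taller with each digit. He shows that a \emph{random} digit costs order $\sqrt{\log N}$. We follow the same scheme, but we \emph{choose} the digits, and we adapt the cells to $\mu$.
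\begin{enumerate}[label=(\arabic*),itemsep=2pt]
\item \emph{Cells} (Lemma~\ref{lem:children}). After $j$ binary digits, each point belongs to one of $2^j$ vertical strips. We cut each strip into cells of $N\mu$-mass one, and the $r$-th lowest point of the strip stands for the $r$-th cell. When a strip is halved, we discard its cells and cut each half afresh. So a point is tied to a rank in its strip, and not to a part of the support of $\mu$.
\item \emph{Local loss} (Lemma~\ref{lem:local}). Among the $r$ lowest points of a strip, the number sent to the left half is the left mass of the $r$ lowest cells, rounded to an integer. This changes the error by at most the rounding error, and the change is not amplified by later digits. Summing over the digits gives Theorem~\ref{thm:main}.
\item \emph{Averages} (Lemma~\ref{lem:avg}). Rounding up raises the error throughout the strip, and rounding down lowers it. We use this choice to keep the horizontal average of the error bounded, in every strip and at every rank. The losses then add up like the steps of a martingale, which gives Theorem~\ref{thm:tail}.
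\item \emph{A third direction} (Lemma~\ref{lem:mult}). Strips in three directions can force almost all points onto the atoms of $\mu$. The digits are then no longer ours to choose. For random atoms, Wei's bound fails with such small probability that it survives a union bound over all multiplicities. This gives Theorem~\ref{thm:three}.
\end{enumerate}

\begin{table}[H]
\centering
\small
\begin{tabular}{@{}lll@{}}
\toprule
Symbol & Meaning & Defined in\\
\midrule
$\sigma$, $n$, $H$ & an instance, its height, its distribution function & Section~\ref{sec:setup}\\
$E(x,r)$ & error of a list at rank $r$ & \eqref{eq:E}\\
$\sigma_c$, $n_c$, $H_c$, $E_c$ & the same objects for the child $c\in\{0,1\}$ & Section~\ref{sec:digit}\\
$f_c(t)$ & mass of the half $c$ up to height $t$ & Section~\ref{sec:digit}\\
$a^-(r)$, $a^+(r)$, $a(r)$ & the two roundings of $f_0(r)$, and the chosen one & Section~\ref{sec:digit}\\
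$\xi$, $\varphi_c$ & rounding error, and the loss it causes in the half $c$ & \eqref{eq:phi}\\
$m_c(r)$ & horizontal average of $E_c(\cdot,r)$ & Section~\ref{sec:avg}\\
$\G_k$ & functions built in $k$ steps with bounded averages & Section~\ref{sec:avg}\\
\bottomrule
\end{tabular}
\caption{Notation for the construction.}
\end{table}

\section{The Proof}\label{sec:proof}

\subsection{Setup}\label{sec:setup}

We first work with normalized measures, and return to $\mu$ in Section~\ref{sec:general}. Let $n\ge0$ be an integer. An \emph{instance of height $n$} is a Borel measure $\sigma$ on $(0,1]\times[0,n]$ whose vertical marginal is Lebesgue measure on $[0,n]$. Its cells are the sets $(0,1]\times(r-1,r]$, each of mass one. Put
\[
H(x,t)=\sigma\bigl((0,x]\times[0,t]\bigr)\qquad(0\le x\le1,\ 0\le t\le n).
\]
The normalization has the following consequence, which we use throughout. For $t\le t'$,
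\begin{equation}\label{eq:slab}
x\mapsto H(x,t')-H(x,t)\quad\text{is nondecreasing, with values in }[0,t'-t].
\end{equation}

A \emph{list} for $\sigma$ is a sequence $z_1,\dots,z_n\in(0,1)$. The entry $z_r$ is the horizontal coordinate of the $r$-th lowest point. A \emph{rank} is an integer $r\in\{0,\dots,n\}$, and the \emph{error} of the list at rank $r$ is
\begin{equation}\label{eq:E}
E(x,r)=\sum_{i=1}^r\1\{z_i\le x\}-H(x,r).
\end{equation}
By \eqref{eq:slab}, the errors at consecutive ranks differ by at most $1$.

We say that $\sigma$ has \emph{depth $k$} if
\[
\sigma\bigl(J\times[0,n]\bigr)\le1+2^{1-k}\qquad\text{for every interval }J=(i2^{-k},(i+1)2^{-k}]\subseteq(0,1],\ i\in\Z .
\]
An instance of depth $0$ has $n\le3$. Both terms of \eqref{eq:E} then lie in $[0,3]$, so every list for it satisfies $|E|\le3$. This is the base case of our inductions.

\subsection{One digit}\label{sec:digit}

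\paragraph{Children.}
Let $C_0=(0,\frac12]$ and $C_1=(\frac12,1]$. For $c\in\{0,1\}$, put
\[
f_c(t)=\sigma(C_c\times[0,t]),\qquad n_c=\lceil f_c(n)\rceil .
\]
Both functions $f_c$ are nondecreasing, and $f_0(t)+f_1(t)=t$. So they are $1$-Lipschitz. The \emph{child} $\sigma_c$ is the sum of two measures. The first is the image of the restriction of $\sigma$ to $C_c\times[0,n]$ under the map
\[
(x,t)\mapsto(2x-c,\ f_c(t)).
\]
The second is Lebesgue measure on $(0,1]\times[f_c(n),n_c]$. We call it the \emph{padding}; its only purpose is to complete the top cell. Let $H_c$ be the distribution function of $\sigma_c$.

\begin{lemma}[Children]\label{lem:children}
The child $\sigma_c$ is an instance of height $n_c$. If $\sigma$ has depth $k\ge1$, then $\sigma_c$ has depth $k-1$. For $u\in(0,1]$ and $t\in[0,n]$,
\begin{equation}\label{eq:H}
H\Bigl(\frac u2,t\Bigr)=H_0(u,f_0(t)),\qquad H\Bigl(\frac{1+u}2,t\Bigr)=f_0(t)+H_1(u,f_1(t)).
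\end{equation}
\end{lemma}

\begin{proof}
The restriction of $\sigma$ to $C_c\times[0,n]$ has a vertical marginal with the continuous distribution function $f_c$. The image of this marginal under $f_c$ is Lebesgue measure on $[0,f_c(n)]$, and the padding extends it to $[0,n_c]$. So $\sigma_c$ is an instance.

The same marginal gives mass zero to $\{s>t:f_c(s)=f_c(t)\}$, and the padding has no mass below height $f_c(n)$. Hence $H_c(u,f_c(t))$ is the $\sigma$-mass of $(\frac c2,\frac{c+u}2]\times[0,t]$. This gives \eqref{eq:H}.

A dyadic interval of length $2^{1-k}$ in the child comes from a dyadic interval of length $2^{-k}$ in $\sigma$. The padding adds at most $2^{1-k}$ to the mass above it. The total is at most $1+2^{1-k}+2^{1-k}=1+2^{1-(k-1)}$.
\end{proof}

\paragraph{Merges.}
Call an integer sequence \emph{slow} if all its increments are $0$ or $1$. Since $f_0$ is nondecreasing and $1$-Lipschitz, the two sequences
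\[
a^-(r)=\lfloor f_0(r)\rfloor,\qquad a^+(r)=\lceil f_0(r)\rceil
\]
are slow. A \emph{merge} is a slow sequence $a(0),\dots,a(n)$ with $a^-(r)\le a(r)\le a^+(r)$ for every $r$. In a merge, $a(0)=0$, and $r-a(r)$ is the floor or the ceiling of $f_1(r)$. So $a(r)$ is a rank of $\sigma_0$, and $r-a(r)$ is a rank of $\sigma_1$.

Suppose that we have lists $z^0$ and $z^1$ for the children, with errors $E_0$ and $E_1$. A merge $a$ interleaves them into the list
\[
z_r=\begin{cases}
z^0_{a(r)}/2&\text{if }a(r)=a(r-1)+1,\\[2pt]
\bigl(1+z^1_{r-a(r)}\bigr)/2&\text{if }a(r)=a(r-1).
\end{cases}
\]
Thus the merge chooses the first binary digit of every point, and the children supply the later digits. The last entry of a child's list may remain unused.

For a rank $r$ and a value $a\in\{a^-(r),a^+(r)\}$, put $r_0=a$ and $r_1=r-a$. Define the \emph{rounding error} $\xi$ and the \emph{losses} $\varphi_0,\varphi_1$ by
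\begin{equation}\label{eq:phi}
\begin{aligned}
\xi&=r_0-f_0(r)=f_1(r)-r_1,\\
\varphi_0(u)&=H_0(u,r_0)-H_0(u,f_0(r)),\\
\varphi_1(u)&=\xi+H_1(u,r_1)-H_1(u,f_1(r)).
\end{aligned}
\end{equation}
They depend only on $\sigma$, $r$ and $a$, and $|\xi|<1$. The next lemma is the main step. The losses are bounded by $|\xi|$ for every instance, and they do not depend on the errors of the children.

\begin{lemma}[Local loss]\label{lem:local}
The functions $\varphi_0$ and $\varphi_1$ are monotone, and their values lie between $0$ and $\xi$. For every merge with $a(r)=a$, the merged list satisfies
\begin{equation}\label{eq:local}
E\Bigl(\frac{c+u}2,r\Bigr)=E_c(u,r_c)+\varphi_c(u)\qquad(c\in\{0,1\},\ u\in(0,1]).
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $\xi\ge0$. By \eqref{eq:slab} for $\sigma_0$, the function $\varphi_0$ is nondecreasing with values in $[0,\xi]$. By \eqref{eq:slab} for $\sigma_1$, so is $\xi-\varphi_1=H_1(\cdot,f_1(r))-H_1(\cdot,r_1)$. If $\xi<0$, the same reasoning shows that $-\varphi_0$ and $\varphi_1-\xi$ are nondecreasing with values in $[0,-\xi]$. This proves the first claim.

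The entries $z_1,\dots,z_r$ are the first $r_0$ entries of $z^0$, moved into $C_0$, and the first $r_1$ entries of $z^1$, moved into $C_1$. So the number of them that are at most $u/2$ is $E_0(u,r_0)+H_0(u,r_0)$. The number that are at most $(1+u)/2$ is $r_0+E_1(u,r_1)+H_1(u,r_1)$. Subtracting the two identities of \eqref{eq:H}, with $t=r$, gives \eqref{eq:local}.
\end{proof}

\subsection{All digits}

\begin{proposition}[Maximum error]\label{prop:max}
Every instance of depth $k$ has a list with $|E(x,r)|\le k/2+3$ for all $x$ and $r$.
\end{proposition}

\begin{proof}
We use induction on $k$; the case $k=0$ was treated in Section~\ref{sec:setup}. For $k\ge1$, the children have depth $k-1$, so they have lists with $|E_c|\le(k-1)/2+3$. The sequence $a(r)=\lfloor f_0(r)+\frac12\rfloor$ is a merge, and it has $|\xi|\le\frac12$ at every rank. Now apply Lemma~\ref{lem:local}, and note that $E(0,r)=0$.
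\end{proof}

This is all that Theorem~\ref{thm:main} needs from the construction. The next subsection is used only for Theorem~\ref{thm:tail}.

\subsection{Controlling the averages}\label{sec:avg}

If the losses at most digits have the same sign, then the error has order $k$ on much of the square. We prevent this by choosing the merge after the lists of the children are known. Write
\[
m_c(r)=\int_0^1E_c(u,r)\,du .
\]
The values of $m_c$ at consecutive ranks differ by at most $1$, because those of $E_c$ do.

\begin{lemma}[Averages]\label{lem:avg}
Suppose that $|m_0|\le3$ and $|m_1|\le3$ at all ranks. Then there is a merge whose list satisfies $\bigl|\int_0^1E(x,r)\,dx\bigr|\le3$ at all ranks.
\end{lemma}

\emph{Why the lemma holds.} At any single rank, one of the two roundings works. The difficulty is that the chosen roundings must form a slow sequence. A rank can force us to round up only if both children have negative averages there, and to round down only if both have positive averages. Two such ranks are too far apart, in both children, to be in conflict.

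\begin{proof}
\emph{Step 1: forced ranks.} By \eqref{eq:local}, a merge with $a(r)=a$ gives the average
\[
\Phi(r,a)=\frac{m_0(a)+m_1(r-a)}2+\frac12\int_0^1(\varphi_0+\varphi_1)
\]
at rank $r$. The last term lies between $0$ and $\xi$. Hence
\begin{equation}\label{eq:onesided}
\Phi(r,a^-(r))\le3,\qquad\Phi(r,a^+(r))\ge-3 .
\end{equation}
Call $r$ \emph{low} if $\Phi(r,a^-(r))<-3$, and \emph{high} if $\Phi(r,a^+(r))>3$. In both cases $a^+(r)=a^-(r)+1$, by \eqref{eq:onesided}. It suffices to find a merge that equals $a^+$ at all low ranks and $a^-$ at all high ranks.

\emph{Step 2: signs.} Let $s$ be low. Since $|\xi|<1$, we have $m_0(a^-(s))+m_1(s-a^-(s))<-4$. Each term is at least $-3$, so each is less than $-1$. Moving by one rank in each child gives
\begin{equation}\label{eq:low}
m_0(a^+(s))<0,\qquad m_1(s-a^+(s))<0 .
\end{equation}
If $r$ is high, then $m_0(a^+(r))+m_1(r-a^+(r))>4$, and therefore
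\begin{equation}\label{eq:high}
m_0(a^+(r))>0,\qquad m_1(r-a^+(r))>0 .
\end{equation}

\emph{Step 3: the merge.} For a low rank $s$, put $b_s(r)=a^+(s)-\max\{s-r,0\}$. This sequence is slow. It is at most $a^+(r)$ for every $r$, because $a^+$ is slow. Let $a$ be the pointwise maximum of $a^-$ and all the $b_s$. A maximum of slow sequences is slow, so $a$ is a merge. It equals $a^+$ at every low rank.

Suppose that $a(r)=a^+(r)$ at a high rank $r$. Then $b_s(r)=a^+(r)$ for some low rank $s$. If $s\le r$, this says that $a^+(s)=a^+(r)$. If $s>r$, it says that $s-a^+(s)=r-a^+(r)$. Either equation contradicts \eqref{eq:low} and \eqref{eq:high}. So $a$ equals $a^-$ at every high rank.
\end{proof}

To state what the recursion produces, we define classes $\G_k$ of Borel functions on $(0,1]$. The class $\G_0$ consists of all $g$ with $|g|\le3$. For $k\ge1$, a function $g$ belongs to $\G_k$ if $|\int_0^1g|\le3$ and
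\begin{equation}\label{eq:G}
g\Bigl(\frac{c+u}2\Bigr)=g_c(u)+\varphi_c(u)\qquad(c\in\{0,1\},\ u\in(0,1])
\end{equation}
for some $g_0,g_1\in\G_{k-1}$ and some monotone functions $\varphi_0,\varphi_1$ with values in $[-1,1]$. By induction, $|g|\le k+3$ for $g\in\G_k$.

\begin{proposition}[Bounded averages]\label{prop:G}
Every instance of depth $k$ has a list with $E(\cdot,r)\in\G_k$ for every rank $r$.
\end{proposition}

\begin{proof}
Every list works for $k=0$. For $k\ge1$, take such lists for the children. Their averages are at most $3$ in absolute value, so we can use the merge of Lemma~\ref{lem:avg}. Lemma~\ref{lem:local} gives \eqref{eq:G}.
\end{proof}

Functions in $\G_k$ have the tails of a sum of $k$ independent bounded terms. The proof is in Appendix~\ref{app:tails}.

\begin{fact}[Tails]\label{fact:tails}
If $g\in\G_k$ and $t>0$, then $\bigl|\{x:|g(x)|\ge t\}\bigr|\le3\exp\bigl(-t^2/(320(k+1))\bigr)$.
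\end{fact}

\subsection{General measures}\label{sec:general}

We use the distributional transform~\cite{Rus09}. Let $\beta$ be a probability measure on $\R$ with distribution function $F$. For $z\in(0,1)$, put $F^{-1}(z)=\min\{x:F(x)\ge z\}$, so that $F^{-1}(z)\le x$ if and only if $z\le F(x)$. Let $X$ have law $\beta$, and let $W$ be independent of $X$ and uniform on $(0,1)$. Then
\[
X^*=F(X-)+W\bigl(F(X)-F(X-)\bigr)
\]
is uniform on $(0,1)$, and $X=F^{-1}(X^*)$ almost surely. Consequently, if the law of $X$ is only bounded by $\kappa\beta$, then $X^*$ has a density bounded by $\kappa$, and still $X=F^{-1}(X^*)$ almost surely.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:tail}]
Let $(X,Y)$ have law $\mu$. Choose a probability measure $\beta$ and a number $\kappa$ such that the law of $X$ is at most $\kappa\beta$. Let $F$ be the distribution function of $\beta$, and let $G$ be that of $Y$. Transform $X$ with $F$ and $Y$ with $G$, and let $\sigma$ be $N$ times the law of $(X^*,NY^*)$. This is an instance of height $N$. It has depth $k=\lceil\log_2(\kappa N)\rceil$, because a vertical strip of width $2^{-k}$ has mass at most $\kappa N2^{-k}\le1$. Moreover,
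\[
N\mu\bigl((-\infty,x]\times(-\infty,y]\bigr)=H\bigl(F(x),NG(y)\bigr).
\]
Given a list $z$ for $\sigma$, let $P$ consist of the points
\[
\Bigl(F^{-1}(z_i),\ G^{-1}\bigl((i-\tfrac12)/N\bigr)\Bigr),\qquad i=1,\dots,N .
\]
The points of height at most $y$ are those with $i\le r$, where $r=\lfloor NG(y)+\frac12\rfloor$. Since $|r-NG(y)|\le\frac12$, property \eqref{eq:slab} gives
\begin{equation}\label{eq:transfer}
\bigl|D_P(x,y)-E(F(x),r)\bigr|\le\tfrac12 .
\end{equation}

For Theorem~\ref{thm:main}, let $\beta$ be the law of $X$, let $\kappa=1$, and take the list of Proposition~\ref{prop:max}. Then $\norm{D_P}\le\frac12\lceil\log_2N\rceil+\frac72\le\frac12\log_2N+4$.

For Theorem~\ref{thm:tail}, let $\beta$ be the average of the law of $X$ and Lebesgue measure on $[0,1]$, let $\kappa=2$, and take the list of Proposition~\ref{prop:G}. Then $\norm{D_P}\le k+\frac72\le\log_2N+6$. For $0\le x\le x'\le1$ we have $F(x')-F(x)\ge(x'-x)/2$. So $|\{x\in[0,1]:F(x)\in S\}|\le2|S|$ for every Borel set $S$. If $t\ge1$ and $|D_P(x,y)|\ge t$, then $|E(F(x),r)|\ge t/2$ by \eqref{eq:transfer}. Fact~\ref{fact:tails} now gives
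\[
\bigl|\{x\in[0,1]:|D_P(x,y)|\ge t\}\bigr|\le6\exp\Bigl(-\frac{t^2}{1280(k+1)}\Bigr).
\]
For $t<1$ the right-hand side exceeds $1$, so the bound holds for all $t>0$. Finally, $k+1\le4\log_2N$.
\end{proof}

\subsection{A third direction}\label{sec:three}

For points $Q_1,\dots,Q_M\in[0,1]^2$ and real weights $w_1,\dots,w_M$, put
\[
\lVert w\rVert_Q=\sup_{x,y\in[0,1]}\Bigl|\sum_{i=1}^Mw_i\,\1\{Q_i\in[0,x]\times[0,y]\}\Bigr| .
\]
We use Wei's theorem without reproving it.

\begin{fact}[{Wei \cite[Theorem~1.1]{Wei26}}]\label{fact:wei}
To each $A>0$ corresponds a $c_A>0$ such that, for all $n\ge1$ and independent uniform $Q_1,\dots,Q_n\in[0,1]^2$,
\[
\Pr\Bigl[\min_{\chi\in\{\pm1\}^n}\lVert\chi\rVert_Q<c_A(\log_2n)^{3/2}\Bigr]\le e^{-An}.
\]
\end{fact}

An approximating set may put several points on one atom. So we need this bound for arbitrary multiplicities in place of two colors.

\begin{lemma}[Multiplicities]\label{lem:mult}
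There is a constant $c_1>0$ such that the following holds for every $M\ge2$. With positive probability, independent uniform points $Q_1,\dots,Q_M\in[0,1]^2$ satisfy
\[
\bigl\lVert(\nu_i-\tfrac12)_{i\le M}\bigr\rVert_Q\ge c_1\log^{3/2}M\qquad\text{for all integers }\nu_1,\dots,\nu_M\ge0 .
\]
\end{lemma}

\begin{proof}
Write $w_i=\nu_i-\frac12$. If $\sum_i\nu_i>3M/4$, then the whole square shows that $\lVert w\rVert_Q>M/4$. There are at most $\binom{2M}M\le4^M$ other vectors $\nu$. Fix one of them. It vanishes on a set $S$ of $s=\lceil M/4\rceil$ indices. Put $\tau=\frac14c_8(\log_2(2s))^{3/2}$, where $c_8$ is the constant of Fact~\ref{fact:wei} for $A=8$.

Obtain $Q'$ from $Q$ by resampling the points with indices in $S$. Given the other points, $Q$ and $Q'$ are independent and identically distributed. By Jensen's inequality,
\[
\Pr\bigl[\lVert w\rVert_Q<\tau\bigr]^2\le\Pr\bigl[\lVert w\rVert_Q<\tau\text{ and }\lVert w\rVert_{Q'}<\tau\bigr].
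\]
On the last event, subtract the two weighted counts. The points outside $S$ cancel, and those in $S$ have weight $-\frac12$. So if we color $Q_i$ by $+1$ and $Q_i'$ by $-1$ for $i\in S$, we get a coloring of $2s$ independent uniform points whose norm is less than $4\tau$. By Fact~\ref{fact:wei}, this has probability at most $e^{-16s}\le e^{-4M}$. Hence $\Pr[\lVert w\rVert_Q<\tau]\le e^{-2M}$.

Since $4^Me^{-2M}<1$, with positive probability every $\nu$ has $\lVert w\rVert_Q\ge\min\{\tau,M/4\}$. This is at least $c_1\log^{3/2}M$, because $2s\ge\max\{2,M/2\}$.
\end{proof}

\paragraph{Quadrants and strips.}
Suppose that all homothets of $B$ have error at most $\tau$ in absolute value. For $p\in B$, the sets $t(B-p)+v$ increase with $t$. If $p$ is a vertex, their union is a translate of the cone of $B$ at $p$. If $p$ is interior to an edge, their union is a closed half-plane. By continuity of measures, these cones and half-planes have error at most $\tau$ in absolute value. Taking monotone limits and complements extends this to all open and closed half-planes whose boundary is parallel to an edge. So an open strip parallel to an edge has error at most $2\tau$ in absolute value.

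\begin{proof}[Proof of Theorem~\ref{thm:three}]
\emph{Step 1: coordinates.} Choose a vertex of $B$. Since $B$ is not a parallelogram, some edge is parallel to neither edge at this vertex. The problem is invariant under invertible affine maps. So we may assume that the cone at the vertex is $(-\infty,0]^2$. After rescaling the axes, the third edge is parallel to the level lines of $\ell(x,y)=x+\eta y$, where $\eta\in\{\pm1\}$.

\emph{Step 2: the measure.} Let $M=\lfloor N^{1/5}\rfloor\ge3$ and $q=M^2$. Fix points $Q_i=(U_i,V_i)$ as in Lemma~\ref{lem:mult}. We may also require that they lie in $(0,1)^2$, and that
\begin{equation}\label{eq:generic}
\ell(U_i,V_j)-\ell(Q_l)\in\Z\quad\text{only if}\quad i=j=l,
\end{equation}
because both properties hold almost surely. The \emph{atoms} are the points $Q_i+v$ with $i\le M$ and $v\in\{0,\dots,q-1\}^2$. Let $N\mu$ give mass $\frac12$ to each atom. This uses mass $M^5/2\le N$, and we add the rest to the atom $Q_1$.

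\emph{Step 3: few points avoid the atoms.} Let $P$ be an $N$-point set, and let $\tau$ be the supremum of the absolute errors of the homothets of $B$. We may assume that $\tau<M/16$, since $M/16=\Omega(\log^{3/2}N)$.

Draw the vertical line, the horizontal line and the level line of $\ell$ through every atom. The three families have at most $Mq$, $Mq$ and $M(2q-1)$ lines. Each family cuts the plane into open strips and two open half-planes, and the three families give at most $4Mq$ such regions in total. Each region has $\mu$-measure zero, so it contains at most $2\tau$ points of $P$.

A point outside all these regions lies on a line of each family. So it has the form $(U_i,V_j)+v$ with $v\in\{0,\dots,q-1\}^2$, and \eqref{eq:generic} gives $i=j$. Thus it is an atom. Hence the number of points of $P$ that are not atoms is at most $8Mq\tau<q^2/2$.

\emph{Step 4: a clean square.} The $q^2$ squares $v+(0,1]^2$ are disjoint. So there is one with $v\ne0$ in which all points of $P$ are atoms. Let $\nu_i$ be the multiplicity of $Q_i+v$ in $P$. The error of the rectangle $v+(0,x]\times(0,y]$ is
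\[
\sum_i(\nu_i-\tfrac12)\,\1\{Q_i\in[0,x]\times[0,y]\}.
\]
It is also a signed sum of the errors of four quadrants, so its absolute value is at most $4\tau$. Lemma~\ref{lem:mult} gives $4\tau\ge c_1\log^{3/2}M=\Omega(\log^{3/2}N)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
If $B$ is a parallelogram, we may assume that it is an axis-parallel square. Theorem~\ref{thm:main} gives $\Delta_B(N)\le2\log_2N+16$. Conversely, we saw above that the errors of the homothets bound those of the quadrants. Let $\mu$ be uniform on $[0,1]^2$. Moving each point to the nearest point of the unit square does not change $D_P$ on $[0,1)^2$. So Schmidt's theorem~\cite{Sch72}, which says that $\sup_{[0,1)^2}|D_P|=\Omega(\log N)$ for $N$ points in the square, gives the lower bound.

For all other polygons, the lower bound is Theorem~\ref{thm:three}. The upper bound follows from~\cite{Nik17} by the standard argument recalled in Appendix~\ref{app:halving}.
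\end{proof}

\section{Related Work and Open Problems}\label{sec:related}

\paragraph{Digits and opposing scales.}
Refining one coordinate while coarsening the other is the organizing idea of Wei's lower bound~\cite{Wei26}, which he traces to Talagrand's work on the Brownian sheet~\cite{Tal94}. Our children perform this refinement, with heights measured by the mass of the current strip. Translating a rank to a child by counting first digits is the query procedure of wavelet trees~\cite{Cha88,GGV03}. Wei and Yi~\cite{WY13} approximate rectangle counts by a data structure that is smaller than the known approximating subsets, but that is not itself a point set.

For the uniform measure, the merge of Proposition~\ref{prop:max} alternates between the two halves, and we recover the construction of van der Corput~\cite{vdC35}. In that case it is classical that the average of the error must be removed to get the optimal $L_2$-discrepancy~\cite{Dav56}, and sub-Gaussian tails were obtained in~\cite{BLPV09}. Those proofs use reflections or digit shifts. Lemma~\ref{lem:avg} takes their place for measures without symmetry.

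\paragraph{Colorings and hard measures.}
Tusn\'ady's problem has now been settled in all dimensions~\cite{Wei26,Lei26,Wen26}. Our results show that, in the plane, it is strictly harder than approximating a measure. The difference lies in the freedom to leave the support. Indeed, let $\mu$ be uniform on the $M=2N$ points of Lemma~\ref{lem:mult}. Then $N$ points from the support have star discrepancy $\Omega(\log^{3/2}N)$, whereas $N$ free points achieve $O(\log N)$.

Ullrich's lower bounds~\cite{Ull26} also use a union bound over the approximating sets. He counts all positions of the points, at a cost of order $\log N$ bits per point. In Section~\ref{sec:three}, the third direction first confines the points to the atoms, which lowers the cost to a constant number of bits per atom. For measures on the line, see Fairchild, Goering and Wei{\ss}~\cite{FGW21}.

\paragraph{Permutations.}
A \emph{permuton} is a probability measure on $[0,1]^2$ with uniform marginals. Maga~\cite{Mag26} studies how well permutons can be approximated by permutations. By Theorem~\ref{thm:main}, every permuton $\mu$ has a permutation $\pi$ of $\{1,\dots,N\}$ with
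\[
\Bigl|\#\{i\le a:\pi(i)\le b\}-N\mu\bigl([0,\tfrac aN]\times[0,\tfrac bN]\bigr)\Bigr|\le\tfrac32\log_2N+12
\]
for all integers $0\le a,b\le N$. To see this, replace both coordinates of the points by their ranks, breaking ties arbitrarily. The $a$ leftmost points and the points with $x\le a/N$ are initial segments of the same order, and their sizes differ by at most $\norm{D_P}$. The same holds vertically, so the error is at most $3\norm{D_P}$.

\paragraph{Open problem 1: the leading constant.}
Theorem~\ref{thm:main} compares an arbitrary measure with the uniform one only up to a constant factor. Is the uniform measure also extremal up to a factor $1+o(1)$? We do not expect the constant $\frac12$ to be optimal.

\paragraph{Open problem 2: bounded densities.}
The measure in Theorem~\ref{thm:three} is atomic and depends on $N$, and the proof relies on strips of measure zero. Suppose instead that $\mu$ has a density on the unit square that is bounded above and below by positive constants. Do the homothets of a triangle then admit error $O(\log N)$?

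\appendix
\section{Tails and Halving}

\subsection{Tails}\label{app:tails}

\begin{proof}[Proof of Fact~\ref{fact:tails}]
Fix $0<\lambda\le\frac16$, and put $\Gamma_k=e^{80\lambda^2(k+1)}$. A \emph{segment} is a subinterval of $(0,1]$ that is empty or has $0$ or $1$ as an endpoint. We show by induction that every $g\in\G_k$ and every segment $J$ satisfy
\[
\text{(a)}\quad\int_0^1e^{\lambda g}\le\Gamma_k\Bigl(1+\lambda\int_0^1g\Bigr),\qquad\qquad
\text{(b)}\quad\int_Je^{\lambda g}\le\Gamma_k\bigl(|J|+12\lambda\bigr).
\]
We use $e^z\le1+z+z^2$ for $|z|\le1$. We also use $\frac12\le1+\lambda\int_0^1g\le\frac32$, which holds in every class $\G_k$.

\emph{The base case.} If $|g|\le3$, then $e^{\lambda g}\le1+\lambda g+9\lambda^2\le1+12\lambda$. This gives (b). It also gives (a), since $1+\lambda\int g+9\lambda^2\le(1+18\lambda^2)(1+\lambda\int g)$.

\emph{The step for (a).} Let $g$ be as in \eqref{eq:G}, and put $w=e^{\lambda\varphi_c}$. Since $w$ is monotone, each set $\{w>t\}$ is a segment. Write
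\[
w=e^{-\lambda}+\int_{e^{-\lambda}}^{e^\lambda}\1\{w>t\}\,dt .
\]
Apply (a) for $g_c$ to the constant term, and (b) for $g_c$ to each segment. This gives
\begin{align*}
\int_0^1we^{\lambda g_c}
&\le\Gamma_{k-1}\Bigl(\int_0^1w+e^{-\lambda}\lambda\int_0^1g_c+12\lambda\,(e^\lambda-e^{-\lambda})\Bigr)\\
&\le\Gamma_{k-1}\Bigl(1+\lambda\int_0^1(\varphi_c+g_c)+40\lambda^2\Bigr).
\end{align*}
In the second line, the three terms contribute $\lambda^2$, $3\lambda^2$ and $36\lambda^2$; we used $1-e^{-\lambda}\le\lambda$ and $e^\lambda-e^{-\lambda}\le3\lambda$. Averaging over $c$ yields
\[
\int_0^1e^{\lambda g}\le\Gamma_{k-1}\Bigl(1+\lambda\int_0^1g+40\lambda^2\Bigr)\le\Gamma_{k-1}(1+80\lambda^2)\Bigl(1+\lambda\int_0^1g\Bigr),
\]
which proves (a).

\emph{The step for (b).} The segment $J$ consists of at most one whole half of $(0,1]$ and one rescaled segment of a half. Use (a) on the whole half, (b) on the other part, and $\varphi_c\le1$ on both. Since $e^\lambda\le1+2\lambda\le\frac43$,
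\[
\int_Je^{\lambda g}\le e^\lambda\,\Gamma_{k-1}\bigl(|J|+\tfrac32\lambda+6\lambda\bigr)\le\Gamma_{k-1}\bigl(|J|+2\lambda+10\lambda\bigr).
\]

\emph{The tail.} By (a), $\int_0^1e^{\lambda g}\le\frac32e^{80\lambda^2(k+1)}$. This also holds for $\lambda>\frac16$, because then $\lambda g\le\lambda(k+3)\le18\lambda^2(k+1)$. Markov's inequality with $\lambda=t/(160(k+1))$ gives $|\{g\ge t\}|\le\frac32\exp(-t^2/(320(k+1)))$. The same bound applies to $-g$, which also belongs to $\G_k$.
\end{proof}

\subsection{Halving}\label{app:halving}

We recall the transference argument (see \cite{ABN18}) that gives $\Delta_B(N)=O(\log^{3/2}N)$. Nikolov \cite[Theorem~2]{Nik17} proved that any $n\ge2$ points in the plane can be colored by $\pm1$ so that the colors in every homothet of $B$ sum to $O_B(\log^{3/2}n)$ in absolute value. This extends to multisets, by first giving opposite colors to pairs of equal points. Some homothet contains all the points. So for even $n$, we can make the two color classes equally large by recoloring $O_B(\log^{3/2}n)$ points. Keeping one class then changes the empirical measure of every homothet by $O_B(n^{-1}\log^{3/2}n)$.

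The homothets of $B$ have finite VC dimension. By the uniform law of large numbers, for large $j$ there are $2^jN$ points whose empirical measure is within $1/N$ of $\mu$ on all homothets. Halve this set $j$ times. The resulting $N$ points have absolute error at most
\[
1+\sum_{i\ge1}O_B\bigl(2^{-i}\log^{3/2}(2^iN)\bigr)=O_B(\log^{3/2}N).
\]

\end{document}
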